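\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{array}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\med}{\operatorname{med}}

\begin{document}
\title{Idempotent multipliers and Leinert sets in non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we construct an infinite discrete group with property (T) which contains no infinite
Leinert set, and for which every idempotent multiplier of the Fourier algebra belongs to the
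Fourier-Stieltjes algebra. Thus neither the absence of infinite Leinert sets nor the validity of the
Cohen-Host idempotent theorem for multipliers characterizes amenability. The group is a residually
finite $2$-group, and there are torsion-free non-amenable examples as well. We also describe the
completely complemented ideals in the Fourier algebras of these groups.
\end{abstract}

\maketitle

\section{Introduction}

One of the landmarks of commutative harmonic analysis is Cohen's description of the idempotent measures
on a locally compact abelian group \cite{Coh}. Host \cite{Host} extended it to Eymard's Fourier-Stieltjes
algebra $B(G)$ of an arbitrary group. For discrete $G$, his theorem says that the idempotents of $B(G)$ are
the characteristic functions of the sets in the \textit{coset ring}, the Boolean algebra generated by the
cosets of subgroups of $G$. Quantitative versions were obtained by Sanders \cite{San} and, very recently,
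by Carenini \cite{Car}.

When $G$ is amenable, $B(G)$ is the whole multiplier algebra $MA(G)$ of the Fourier algebra $A(G)$, so
Host's theorem describes all the idempotent multipliers. Free groups behave very differently. Leinert
\cite{Lei} found infinite subsets $E$ of the free group $F_2$ with the property that every function in
$\ell^2(E)$ is a bounded convolver of $\ell^2(F_2)$. Such sets are now called \textit{Leinert sets}. Every
bounded function supported on a Leinert set is a multiplier, and in this way one obtains idempotent
multipliers outside $B(G)$ (see \cite{FP} and \cite{Lei}). Leinert sets have since been a standard source
of counterexamples. They give bounded representations of $A(G)$ that are not completely bounded \cite{CS},
and complemented ideals that are not completely complemented \cite{BFZ}.

Several conclusions first drawn from Leinert sets are now known for every non-amenable discrete group.
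Nebbia \cite{Neb} showed that $MA(G)\neq B(G)$ for all such groups, and Losert \cite{Los} settled the
locally compact case. Bo\.zejko \cite{Boz85} proved that even the algebra $M_{cb}A(G)$ of completely bounded
multipliers is larger than $B(G)$. The recent preprint \cite{FMA} shows that $M_{cb}A(G)\ne MA(G)$ for all
countable non-amenable groups. None of these results produces an idempotent. This leaves two analytic
forms of von Neumann's problem on free subgroups, which to our knowledge have remained open.
\textit{Does every non-amenable discrete group contain an infinite Leinert set? Failing that, does it at
least have an idempotent multiplier that is not in $B(G)$?}

The closest earlier work that we know of is due to Gerasimova, Gruber, Monod and Thom \cite{GGMT}. Using
graphical small cancellation, they built a non-amenable group whose Littlewood functions all lie in
$\ell^p$ for some finite $p$. By a theorem of Pisier \cite[Theorems 0.1 and 3.3]{Pis}, their group has no
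infinite $L$-set, that is, no infinite set for which Leinert's inequality holds with operator
coefficients. However, a Leinert set need not be an $L$-set (see \cite{Boz81} and \cite{BFZ}), and the
estimates in \cite{GGMT} do not exclude Leinert sets. As for idempotents, it is known that completely
bounded idempotent multipliers of sufficiently small norm come from cosets (\cite{FR}, \cite{Stan},
\cite{MP}).

In this paper we will answer both questions in the negative (Theorem \ref{thm-main}). We construct an
infinite residually finite $2$-group $\Gamma$ with property (T) such that every integer-valued function in
$MA(\Gamma)$ is a finite signed sum of characteristic functions of cosets. The number of terms is bounded
in terms of the multiplier norm, and complete boundedness is not assumed. Moreover, every infinite subset
of $\Gamma$ meets some coset of a locally finite subgroup in an infinite set, and the Leinert constant of a
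finite set $S\subseteq\Gamma$ grows at least like a power of $\log\abs{S}$.

We end the introduction with a word on the method. Golod \cite{Gol} constructed, for each fixed $k$,
infinite finitely generated groups in which any $k$ elements generate a finite subgroup. Ershov
\cite{Er08} showed that Golod-Shafarevich groups can have property (T), and Ershov and Jaikin-Zapirain
\cite{EJ13} used weights to decide which subgroups can be made finite in an infinite quotient. Our group
is a simple variant of these constructions, and its property (T) comes from \cite{EJ10}. We arrange that
Golod's property holds for every $k$, on a subgroup of finite index depending on $k$. Leinert sets are then
excluded by the pigeonhole principle. For idempotents, we apply Host's theorem to an ultraproduct of these
subgroups, and show that the resulting cosets can be brought back to the original group.

\section{Preliminaries}

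All groups in this paper are discrete. By a \textit{coset} we mean a left coset of some subgroup. We write
$1_E$ for the characteristic function of a set $E$, and $\delta_s$ for $1_{\{s\}}$.

Let $G$ be a group with left regular representation $\lambda$, reduced $C^*$-algebra $C^*_r(G)$ and von
Neumann algebra $VN(G)$. We refer to \cite{Eym} for the following facts. The algebra $B(G)$ consists of
the functions
\[u(s)=\la \pi(s)\xi,\eta\ra,\]
where $\pi$ is a unitary representation of $G$, and $\norm{u}_{B(G)}$ is the least possible value of
$\norm{\xi}\norm{\eta}$. The closed balls of $B(G)$ are closed under pointwise limits of nets, and
$\norm{1_C}_{B(G)}=1$ for every coset $C$. The algebra $A(G)$ is the closure in $B(G)$ of the finitely
supported functions. It contains the coefficients of $\lambda$, and it is the predual of $VN(G)$ under the
pairing $\la\lambda(s),v\ra=v(s)$. It acts on $VN(G)$ by $\la v\cdot T,w\ra=\la T,vw\ra$.

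A function $u$ on $G$ belongs to $MA(G)$ if $uA(G)\subseteq A(G)$. In this case $\norm{u}_{MA(G)}$ is the
norm of the operator $v\mapsto uv$ on $A(G)$. If $u\in B(G)$, then this operator is completely bounded.

\begin{defn}
The \textit{Leinert constant} $\kappa(E)$ of a set $E\subseteq G$ is the least $K\in[0,\infty]$ such that
\[\Big\Vert\sum_{s\in E}a_s\lambda(s)\Big\Vert\le K\Big(\sum_{s\in E}\abs{a_s}^2\Big)^{\frac12}\]
for all finitely supported families of scalars $(a_s)$. We call $E$ a \textit{Leinert set} if
$\kappa(E)<\infty$.
\end{defn}

\begin{defn}
The \textit{length} $\ell(f)$ of a function $f:G\to\Z$ is the least $L$ such that
\[f=\pm1_{C_1}\pm\cdots\pm1_{C_L}\]
for some cosets $C_1,\dots,C_L$, which need not be distinct. If there is no such expression, we put
$\ell(f)=\infty$.
\end{defn}

Clearly $\norm{f}_{B(G)}\le\ell(f)$. A non-empty intersection of two cosets is a coset, so the functions of
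finite length form a unital ring. It follows that $E$ is in the coset ring if and only if
$\ell(1_E)<\infty$. We will use the idempotent theorem in the following form.

\begin{thm}[Host \cite{Host}]\label{thm-host}
Let $G$ be any group. Every integer-valued function in $B(G)$ has finite length.
\end{thm}

This follows from the usual statement for idempotents, since an integer-valued $u\in B(G)$ has finite range
and the characteristic function of each of its level sets is a polynomial in $u$.

The next lemma records the standard consequences of amenability that we need.

\begin{lem}\label{lem-amenable}
Let $C$ be a coset of an amenable subgroup of $G$.\\
$($i$)$ If $u\in MA(G)$, then $u1_C\in B(G)$ and $\norm{u1_C}_{B(G)}\le\norm{u}_{MA(G)}$.\\
$($ii$)$ If $(a_s)_{s\in C}$ is finitely supported and non-negative, then
$\norm{\sum_s a_s\lambda(s)}=\sum_s a_s$.\\
$($iii$)$ If $E\cap C$ has at least $k$ elements, then $\kappa(E)\ge\sqrt{k}$.
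\end{lem}

\begin{proof}
Write $C=tH$ with $H$ amenable. There is a net of unit vectors $\xi_i\in\ell^2(H)\subseteq\ell^2(G)$ such
that $\la\lambda(h)\xi_i,\xi_i\ra\to1$ for all $h\in H$. The functions
$v_i(s)=\la\lambda(s)\xi_i,\lambda(t)\xi_i\ra$ lie in the unit ball of $A(G)$, vanish outside $C$, and
converge pointwise to $1_C$. Hence $uv_i\to u1_C$ pointwise, which gives (i). Pairing
$\sum_s a_s\lambda(s)$ with $v_i$ gives the non-trivial inequality in (ii). Finally, (iii) follows from
(ii) by taking $k$ coefficients equal to $1$.
\end{proof}

In view of (i), for any function $u$ on $G$ we put
\[\norm{u}_{am}=\sup\{\norm{u1_C}_{B(G)} : C \text{ is a coset of an amenable subgroup}\},\]
where functions outside $B(G)$ are given infinite norm. This quantity is invariant under left
translations, and
\begin{equation}\label{eq-am}
\norm{u}_\infty\le\norm{u}_{am}\le\norm{u}_{MA(G)}.
\end{equation}

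Finally, our construction rests on two results from algebra. The first is the Golod-Shafarevich theorem
\cite{GS}; see \cite[Section 2.1]{Er12} for a proof.

\begin{thm}\label{thm-GS}
Let $K$ be a field, and let $Q$ be a set of non-zero homogeneous elements of degree at least $2$ in the
free associative algebra $K\la x,y\ra$. Suppose that
\[1-2\tau+\sum_{q\in Q}\tau^{\deg q}<0\]
for some $0<\tau<1$. Then the quotient of $K\la x,y\ra$ by the ideal generated by $Q$ is infinite
dimensional.
\end{thm}

For a unital ring $R$, let $EL_3(R)$ be the subgroup of $GL_3(R)$ generated by the elementary matrices
$1+re_{ij}$, where $r\in R$ and $i\ne j$.

\begin{thm}[Ershov and Jaikin-Zapirain {\cite[Theorem 1.1]{EJ10}}]\label{thm-EJ}
If $R$ is a finitely generated unital associative ring, then $EL_3(R)$ has property (T).
\end{thm}

We recall that property (T) passes to subgroups of finite index, that a group with property (T) is finitely
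generated, and that an infinite group with property (T) is not amenable \cite{BHV}.

\section{General theory of asymptotically amenable groups}\label{sec-general}

In this section we isolate a group theoretic condition under which Leinert sets and idempotent multipliers
behave as they do in an amenable group. Non-amenable examples will be given in Section \ref{sec-example}.

\begin{defn}
We say that a group is \textit{$k$-amenable} if any $k$ of its elements generate an amenable subgroup. We
say that $G$ is \textit{asymptotically amenable} if, for every $k\ge1$, it has a $k$-amenable subgroup of
finite index.
\end{defn}

\begin{lem}\label{lem-extension}
Let $q:G'\to G$ be a homomorphism with amenable kernel. If $G$ is asymptotically amenable, then so is $G'$.
\end{lem}

\begin{proof}
If $H$ is $k$-amenable and has finite index in $G$, then $q^{-1}(H)$ has finite index in $G'$. It is
$k$-amenable because amenability is preserved by subgroups and extensions.
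\end{proof}

\subsection{Leinert sets}

\begin{prop}\label{prop-leinert}
Let $G$ be asymptotically amenable. For every $K>0$ there is an $N$ such that each $E\subseteq G$ with
$\kappa(E)\le K$ has at most $N$ elements. In particular, every Leinert set in $G$ is finite.
\end{prop}

\begin{proof}
Choose an integer $k>K^2$ and a $k$-amenable subgroup $H$ of finite index. Any $k$ elements of a coset $tH$
lie in a coset of an amenable subgroup. By Lemma \ref{lem-amenable}(iii), $E$ has fewer than $k$ elements
in each coset of $H$. So we may take $N=k[G:H]$.
\end{proof}

\subsection{Idempotent multipliers}

We will apply Theorem \ref{thm-host} to an ultraproduct of groups. The difficulty is that the subgroups it
provides need not be ultraproducts of subgroups. The next two lemmas get around this. They are in the
spirit of the analysis of definable cosets by Hrushovski and Pillay \cite{HP}. The main tool is
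B.~H.~Neumann's lemma \cite{Neu}, which says that no group is a finite union of cosets of subgroups of
infinite index.

Given a subgroup $H$ of $G$, we call a function \textit{$H$-simple} if it is a finite integer combination
of characteristic functions of cosets of $H$. If $f$ has finite length, we let $r(f)$ be the least $r\ge0$
such that $f=f_1+\cdots+f_r$, where each $f_i$ is $H_i$-simple for some subgroup $H_i$. We write $\med$ for
the median of a list of integers of odd length.

\begin{lem}\label{lem-median}
Let $G$ be any group, and let $f:G\to\Z$ be a non-zero function of finite length. Then there are a subgroup
$H$, an integer $n\ge0$ and elements $h_1,\dots,h_{2n+1}\in G$ such that the function
\[\varphi(x)=\med\big(f(xh_1),\dots,f(xh_{2n+1})\big)\]
is $H$-simple and $r(f-\varphi)<r(f)$.
\end{lem}

\begin{proof}
Write $f=f_1+\cdots+f_r$, where $r=r(f)$ and $f_i$ is $H_i$-simple. We put $i\preceq j$ if
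$[H_i:H_i\cap H_j]<\infty$. This relation is transitive, since
\[[H_i:H_i\cap H_k]\le[H_i:H_i\cap H_j]\,[H_j:H_j\cap H_k].\]
If $i\preceq j\preceq i$ with $i\ne j$, then $f_i+f_j$ is $(H_i\cap H_j)$-simple, contrary to the
minimality of $r$. Thus $\preceq$ is a partial order, and we may assume that the index $1$ is maximal. With
$H=H_1$, this means that
\[[H:H\cap H_i]=\infty\qquad(2\le i\le r).\]

Choose cosets $C_1,\dots,C_n$ of the subgroups $H_2,\dots,H_r$ that cover the support of $f-f_1$. If $r=1$,
we take $n=0$. By Neumann's lemma, we can successively pick
\[h_j\in H\setminus\bigcup_{k<j}\ \bigcup_{i=2}^r h_k(H\cap H_i)\qquad(1\le j\le 2n+1).\]
Now fix $x\in G$. For $j\ne k$ and $i\ge2$ we have $h_k^{-1}h_j\notin H_i$, so each $C_l$ contains $xh_j$
for at most one $j$. Hence there are at least $n+1$ indices $j$ for which $xh_j$ lies in none of the $C_l$.
For these indices,
\[f(xh_j)=f_1(xh_j)=f_1(x).\]
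A value that occurs $n+1$ times in a list of length $2n+1$ is its median. Therefore $\varphi=f_1$, and
$r(f-\varphi)\le r-1$.
\end{proof}

Let $\U$ be a free ultrafilter on $\mathbb{N}$. We say that a statement holds for \textit{almost all} $m$
if it holds on a set in $\U$. The ultraproduct $\Gb$ of a sequence of groups $(G_m)$ is the quotient of
$\prod_m G_m$ in which two sequences are identified when they agree for almost all $m$. We write $[x_m]$
for the class of $(x_m)$. Uniformly bounded functions $f_m:G_m\to\Z$ have an \textit{ultralimit}
$f:\Gb\to\Z$, which is determined by the requirement that $f([x_m])=f_m(x_m)$ for almost all $m$.

\begin{lem}\label{lem-descent}
Let $f_m:G_m\to\Z$ be uniformly bounded functions with ultralimit $f$. If $f$ has finite length, then there
is an $L$ such that $\ell(f_m)\le L$ for almost all $m$.
\end{lem}

\begin{proof}
We use induction on $r(f)$. If $f=0$, then $f_m=0$ for almost all $m$. Indeed, otherwise we could choose
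$x_m$ with $f_m(x_m)\ne0$ for almost all $m$, and then $f([x_m])\ne0$.

Suppose that $f\ne0$, and take $H\subseteq\Gb$, $h_j=[h_{j,m}]$ and $\varphi$ from Lemma \ref{lem-median}.
Then $\varphi$ is the ultralimit of the functions
\[\varphi_m(x)=\med\big(f_m(xh_{1,m}),\dots,f_m(xh_{2n+1,m})\big)\qquad(x\in G_m),\]
which are bounded by $b=\sup_m\norm{f_m}_\infty$. Consider the subgroups
\[K_m=\{g\in G_m:\varphi_m(xg)=\varphi_m(x)\text{ for all }x\in G_m\}.\]
We first claim that
\begin{equation}\label{eq-stabilizer}
[g_m]\in H\quad\Longrightarrow\quad g_m\in K_m\text{ for almost all }m.
\end{equation}
If not, we can choose $x_m$ with $\varphi_m(x_mg_m)\ne\varphi_m(x_m)$ for almost all $m$. Then
$\varphi([x_m][g_m])\ne\varphi([x_m])$, which is impossible because $\varphi$ is $H$-simple.

Next, cover the support of $\varphi$ by cosets $c_1H,\dots,c_tH$, and write $c_l=[c_{l,m}]$. We claim that,
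for almost all $m$,
\begin{equation}\label{eq-support}
\operatorname{supp}\varphi_m\subseteq c_{1,m}K_m\cup\cdots\cup c_{t,m}K_m.
\end{equation}
If not, for almost all $m$ we can choose $x_m\in\operatorname{supp}\varphi_m$ outside this union. Then
$\varphi([x_m])\ne0$, so $[c_{l,m}^{-1}x_m]\in H$ for some $l$. By \eqref{eq-stabilizer},
$x_m\in c_{l,m}K_m$ for almost all $m$, which is a contradiction.

Since $\varphi_m$ is constant on the cosets of $K_m$, it follows from \eqref{eq-support} that
$\ell(\varphi_m)\le tb$ for almost all $m$. The induction hypothesis applies to the functions
$f_m-\varphi_m$, whose ultralimit is $f-\varphi$. As $\ell$ is subadditive, this completes the proof.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{thm-idempotent}
Let $G$ be asymptotically amenable, and let $M>0$. There is an $L=L(G,M)$ such that every function
$u:G\to\Z$ with $\norm{u}_{am}\le M$ has length at most $L$. In particular, this holds whenever
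$\norm{u}_{MA(G)}\le M$, and $1_E\in MA(G)$ if and only if $E$ is in the coset ring of $G$.
\end{thm}

\begin{proof}
Let $\mathcal{X}$ be the set of functions $u:G\to\Z$ with $\norm{u}_{am}\le M$. For each $m$, fix an
$m$-amenable subgroup $G_m$ of finite index in $G$. We claim that there is an $m$ such that
\begin{equation}\label{eq-claim}
\ell(u|_{G_m})\le m\qquad\text{for all }u\in\mathcal{X}.
\end{equation}

Suppose not. Then for each $m$ there is a $u_m\in\mathcal{X}$ such that $f_m=u_m|_{G_m}$ has length greater
than $m$. By \eqref{eq-am}, the $f_m$ are bounded by $M$. Let $\Gb$ be the ultraproduct of the $G_m$, and
let $f$ be the ultralimit of the $f_m$. We will show that $f\in B(\Gb)$.

Let $S=\{[x_{1,m}],\dots,[x_{k,m}]\}$ be a finite subset of $\Gb$. For $m\ge k$, the subgroup $H_m$ of
$G_m$ generated by $x_{1,m},\dots,x_{k,m}$ is amenable. Hence $\norm{u_m1_{H_m}}_{B(G)}\le M$. So there are
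unitary representations $\pi_m$ of $G_m$, and vectors with $\norm{\xi_m}\le1$ and $\norm{\eta_m}\le M$, such
that
\[f_m(x)=\la\pi_m(x)\xi_m,\eta_m\ra\qquad(x\in H_m).\]
The $\pi_m$ define a unitary representation of $\Gb$ on the ultraproduct of their Hilbert spaces. Its
coefficient
\[v_S([x_m])=\lim_{m\to\U}\la\pi_m(x_m)\xi_m,\eta_m\ra\]
has norm at most $M$ in $B(\Gb)$, and it agrees with $f$ on $S$. As $S$ increases, the net $(v_S)$
converges pointwise to $f$. Thus $f\in B(\Gb)$.

By Theorem \ref{thm-host}, $f$ has finite length. By Lemma \ref{lem-descent}, $\ell(f_m)$ is then bounded on
an infinite set of indices $m$. This contradicts $\ell(f_m)>m$, and so \eqref{eq-claim} is proved.

Now fix $m$ as in \eqref{eq-claim}, and let $u\in\mathcal{X}$. For each $t\in G$, the function
$s\mapsto u(ts)$ is again in $\mathcal{X}$, so $\ell(u1_{tG_m})\le m$. Summing over the cosets of $G_m$
gives $\ell(u)\le m[G:G_m]$. The remaining assertions follow from \eqref{eq-am} and the inclusion
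$B(G)\subseteq MA(G)$.
\end{proof}

\subsection{Complemented ideals}

For $E\subseteq G$, let $I(E)=\{v\in A(G):v|_E=0\}$. To pass from projections to multipliers we use two
known devices. A module map is tested against the idempotents $\delta_s$, as in \cite[Section 5]{FLS}, and a
completely bounded map is averaged by the method of Haagerup \cite{Haa}.

\begin{thm}\label{thm-ideals}
Let $G$ be asymptotically amenable, and let $I$ be a closed ideal of $A(G)$. Then the following are
equivalent:\\
$($i$)$ $I=I(E)$ for some $E$ in the coset ring of $G$;\\
$($ii$)$ there is a completely bounded projection from $A(G)$ onto $I$;\\
$($iii$)$ there is a completely bounded projection from $VN(G)$ onto $I^\perp$;\\
$($iv$)$ there is a bounded projection from $VN(G)$ onto $I^\perp$ which is an $A(G)$-module map.
\end{thm}

\begin{proof}
If (i) holds, then multiplication by $1_{G\setminus E}\in B(G)$ is a completely bounded module projection
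onto $I$. This gives (ii), and the adjoint of the complementary projection gives (iv). In the same way,
(ii) implies (iii).

Now let $P$ be a projection as in (iii) or (iv), and let $E$ be the set of common zeros of $I$. If
$s\in E$, then $\lambda(s)\in I^\perp$. If $s\notin E$, then $\delta_s\in\delta_sI\subseteq I$. Hence
\[\la P\lambda(s),\delta_s\ra=1_E(s)\qquad(s\in G).\]
We claim that there is a constant $K$ such that, for all finitely supported $(a_s)$,
\begin{equation}\label{eq-projection}
\Big\Vert\sum_{s\in E}a_s\lambda(s)\Big\Vert\le K\Big\Vert\sum_{s\in G}a_s\lambda(s)\Big\Vert.
\end{equation}
In case (iv) we have
\[P\lambda(s)=P(\delta_s\cdot\lambda(s))=\delta_s\cdot P\lambda(s)=1_E(s)\lambda(s),\]
so we can take $K=\norm{P}$. In case (iii), define an isometry $V:\ell^2(G)\to\ell^2(G)\otimes\ell^2(G)$ by
$V\delta_t=\delta_t\otimes\delta_t$. Comparing matrix entries shows that
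$V^*(\lambda(s)\otimes T)V=\la T,\delta_s\ra\lambda(s)$ for all $T\in VN(G)$. Therefore
\[\sum_{s\in E}a_s\lambda(s)=V^*\Big(\sum_{s\in G}a_s\lambda(s)\otimes P\lambda(s)\Big)V.\]
Since $\lambda\otimes\lambda$ is equivalent to a multiple of $\lambda$, we can take $K=\norm{P}_{cb}$.

By duality and Kaplansky's density theorem, \eqref{eq-projection} gives
$\norm{1_Ev}_{A(G)}\le K\norm{v}_{A(G)}$ for finitely supported $v$, and hence for all $v\in A(G)$. So
$1_E\in MA(G)$, and $E$ is in the coset ring by Theorem \ref{thm-idempotent}.

Finally, it is clear that $I\subseteq I(E)$. If $v\in I(E)$ is the limit of finitely supported functions
$v_n$, then the functions $1_{G\setminus E}v_n$ belong to $I$ and converge to $v$. Thus $I=I(E)$.
\end{proof}

\subsection{Power bounded multipliers}

Theorem \ref{thm-idempotent} also gives a theorem of Beurling-Helson type for multipliers. The proof
follows Cohen's method of passing to a graph \cite{Coh2}. For the corresponding theory in $B(G)$, see
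\cite{KU}. By a \textit{translated character} we mean a function that vanishes outside a coset $tK$ and has
the form $s\mapsto\chi(t^{-1}s)$ on $tK$, where $\chi:K\to\T$ is a homomorphism. Such a function is a
translate of a positive definite function, so it lies in $B(G)$.

\begin{thm}\label{thm-power}
Let $G$ be asymptotically amenable, and let $u\in MA(G)$ satisfy $\sup_{n\ge1}\norm{u^n}_{MA(G)}<\infty$.
Put $E=\{s\in G:\abs{u(s)}=1\}$. Then $u1_E$ is a finite linear combination of translated characters. In
particular, $u1_E\in B(G)$.
\end{thm}

\begin{proof}
Let $M=\sup_n\norm{u^n}_{MA(G)}$, and note that $\abs{u}\le1$. We regard $\T$ as a discrete group. By Lemma
\ref{lem-extension}, $\T\times G$ is asymptotically amenable. The function
\[f(z,s)=\lim_{N\to\infty}\frac1N\sum_{n=1}^N z^{-n}u(s)^n\]
equals $1$ if $z=u(s)$, and $0$ otherwise. A coset $C'$ of an amenable subgroup of $\T\times G$ projects
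onto a coset $C$ of an amenable subgroup of $G$. By Lemma \ref{lem-amenable}(i), each function
$z^{-n}(u^n1_C)(s)1_{C'}(z,s)$ has norm at most $M$ in $B(\T\times G)$. Hence $\norm{f}_{am}\le M$, and $f$
has finite length by Theorem \ref{thm-idempotent}.

We say that a function on $\T\times G$ has \textit{finite fibres} if its support meets each $\T\times\{s\}$
in a finite set. If a function has finite fibres, then so does the function $\varphi$ obtained from it in
Lemma \ref{lem-median}, and so does their difference. Applying that lemma repeatedly, we can write $f$ as a
finite sum $\sum_l n_l1_{C_l}$, where the $C_l$ are cosets and each $1_{C_l}$ has finite fibres. Then
\[u(s)1_E(s)=\sum_{z\in\T}zf(z,s)=\sum_l n_l\sum_{z\in\T}z1_{C_l}(z,s).\]

Write $C_l=(w,t)H$. Each non-empty fibre of $C_l$ is a coset of the finite group $Z=\{z:(z,e)\in H\}$. If
$Z\ne\{1\}$, then the inner sum is identically zero. If $Z=\{1\}$, then $H=\{(\chi(k),k):k\in K\}$ for a
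subgroup $K$ of $G$ and a homomorphism $\chi:K\to\T$. In this case the inner sum is $w\chi(t^{-1}s)$ on
$tK$, and $0$ elsewhere.
\end{proof}

\section{The algebra $R$ and the groups $\Gamma$ and $\widetilde{\Gamma}$}\label{sec-example}

In this section we construct asymptotically amenable groups that are not amenable. Throughout, we fix a
number $0<\alpha<1$ and put
\[\tau=2^{-\alpha}\in(\tfrac12,1),\qquad c=\frac{1-\tau}{9}.\]

\subsection{Construction of $R$}

Let $\mathbb{F}_2$ be the field with two elements. The \textit{weight} of a finite set $W$ of non-zero
homogeneous elements of a graded algebra is $\sum_{w\in W}\tau^{\deg w}$. The next proposition is a weighted
form of Golod's construction \cite{Gol}.

\begin{prop}\label{prop-algebra}
There is an infinite dimensional graded quotient $R=\bigoplus_{n\ge0}R_n$ of $\mathbb{F}_2\la x,y\ra$ in
which every finite set of non-zero homogeneous elements of weight less than $1$ generates a finite
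nilpotent (non-unital) subalgebra.
\end{prop}

\begin{proof}
Let $W_1,W_2,\dots$ be a list of all the non-empty finite sets of non-zero homogeneous elements of the
countable algebra $\mathbb{F}_2\la x,y\ra$ whose weight is less than $1$. Their elements necessarily have
positive degree. Let $\theta_i$ be the weight of $W_i$, and choose $N_i\ge2$ with
$\theta_i^{N_i}<2^{-i}(2\tau-1)$. Let $Q$ be the set of all products $w_1\cdots w_{N_i}$, where $i\ge1$ and
$w_1,\dots,w_{N_i}\in W_i$. Then
\[\sum_{q\in Q}\tau^{\deg q}\le\sum_{i\ge1}\theta_i^{N_i}<2\tau-1.\]
By Theorem \ref{thm-GS}, the quotient $R$ of $\mathbb{F}_2\la x,y\ra$ by the ideal generated by $Q$ is
infinite dimensional.

A non-empty set $W\subseteq R$ as in the statement is the image of some $W_i$, since each of its elements
has a homogeneous lift of the same degree. So every product of $N_i$ elements of $W$ is zero. The subalgebra
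generated by $W$ is therefore nilpotent, and it is spanned over $\mathbb{F}_2$ by finitely many products.
\end{proof}

\subsection{Construction of $\Gamma$}

For $m\ge1$, consider the ideal $J_m=\bigoplus_{n\ge m}R_n$ of $R$ and the normal subgroup
\[\Gamma_m=\{g\in EL_3(R):g-1\in M_3(J_m)\}\]
of $EL_3(R)$. We define $\Gamma=\Gamma_1$. Since $\dim R/J_m<2^m$ and $EL_3(R)/\Gamma_m$ embeds in
$GL_3(R/J_m)$, we have
\begin{equation}\label{eq-index}
[\Gamma:\Gamma_m]\le[EL_3(R):\Gamma_m]\le 2^{9\cdot2^m}.
\end{equation}
It is also clear that $\bigcap_m\Gamma_m$ is trivial.

\begin{lem}\label{lem-small}
Let $(g_j)$ be a finite or infinite sequence with $g_j\in\Gamma_{m_j}$ and $\sum_j\tau^{m_j}<c$. Then the
$g_j$ generate a locally finite $2$-group.
\end{lem}

\begin{proof}
It suffices to consider a finite sequence. Let $W$ be the finite set of all non-zero homogeneous components
of the entries of the matrices $g_j-1$. The matrix $g_j-1$ contributes at most nine elements in each degree
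$n\ge m_j$, and none in lower degrees. So the weight of $W$ is at most
\[\sum_j\frac{9\tau^{m_j}}{1-\tau}<1.\]
By Proposition \ref{prop-algebra}, $W$ generates a finite nilpotent subalgebra $D$. Then $1+M_3(D)$ is a
finite $2$-group, and it contains every $g_j$.
\end{proof}

\begin{prop}\label{prop-group}
The group $\Gamma$ is an infinite, finitely generated, residually finite $2$-group with property (T). It is
asymptotically amenable but not amenable.
\end{prop}

\begin{proof}
The ring $R$ is infinite and finitely generated. Hence $EL_3(R)$ is infinite, and it has property (T) by
Theorem \ref{thm-EJ}. By \eqref{eq-index}, the same is true of $\Gamma$. In particular, $\Gamma$ is finitely
generated and not amenable. The subgroups $\Gamma_m$ show that it is residually finite.

If $k\tau^m<c$, then by Lemma \ref{lem-small} any $k$ elements of $\Gamma_m$ generate a finite $2$-group.
Thus $\Gamma$ is asymptotically amenable. Finally, if $g=1+a\in\Gamma$, then
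$g^{2^n}=1+a^{2^n}\in\Gamma_{2^n}$. Taking $n$ large, we see that the order of $g$ is a power of $2$.
\end{proof}

\subsection{Subsets of $\Gamma$}

For the group $\Gamma$ we can say considerably more than Proposition \ref{prop-leinert}.

\begin{prop}\label{prop-subsets}
$($i$)$ Every infinite subset of $\Gamma$ meets some coset of a locally finite subgroup in an infinite
set.\\
$($ii$)$ Every non-empty finite set $S\subseteq\Gamma$ has at least
$c\,\big(\frac{1}{20}\log_2\abs{S}\big)^{\alpha}$ elements in some coset of a finite subgroup.
\end{prop}

\begin{proof}
(i) Let $E$ be infinite, and choose $m_1<m_2<\cdots$ with $\sum_j\tau^{m_j}<c$. By \eqref{eq-index}, there
is a decreasing sequence $C_1\supseteq C_2\supseteq\cdots$ such that $C_j$ is a coset of $\Gamma_{m_j}$ and
$E\cap C_j$ is infinite. Pick distinct elements $s_j\in E\cap C_j$. Then $s_j^{-1}s_{j+1}\in\Gamma_{m_j}$,
so by Lemma \ref{lem-small} these elements generate a locally finite group $H$. All the $s_j$ lie in
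$s_1H$.

(ii) Let $N=\log_2\abs{S}$. If $N<20$, a single element of $S$ will do. Otherwise, choose $m\ge1$ with
$10\cdot2^m\le N<20\cdot2^m$, and put $k=\lceil c\tau^{-m}\rceil$. Note that $k\le2^m$. By
\eqref{eq-index}, some coset of $\Gamma_m$ contains at least $2^{N-9\cdot2^m}\ge2^{2^m}\ge k$ elements of
$S$. Let $s_1,\dots,s_k$ be $k$ of them. Since $(k-1)\tau^m<c$, Lemma \ref{lem-small} shows that
$s_1^{-1}s_2,\dots,s_1^{-1}s_k$ generate a finite group $H$. The $s_j$ lie in $s_1H$, and
$k\ge c\,2^{\alpha m}\ge c(N/20)^\alpha$.
\end{proof}

We now have everything that is needed for our main theorem.

\begin{thm}\label{thm-main}
For every $0<\alpha<1$, there is an infinite, finitely generated, residually finite $2$-group $\Gamma$ with
property (T), and hence not amenable, such that the following hold.\\
$($i$)$ $\Gamma$ contains no infinite Leinert set. Moreover, there is a $c'>0$ such that
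\[\kappa(S)\ge c'(\log\abs{S})^{\alpha/2}\]
for every non-empty finite set $S\subseteq\Gamma$.\\
$($ii$)$ Every idempotent of $MA(\Gamma)$ belongs to $B(\Gamma)$. Moreover, for every $M>0$ there is an $L$
such that each integer-valued multiplier of norm at most $M$ is a signed sum of at most $L$ characteristic
functions of cosets.
\end{thm}

\begin{proof}
The group theoretic assertions are contained in Proposition \ref{prop-group}. Part (i) follows from
Proposition \ref{prop-subsets} and Lemma \ref{lem-amenable}(iii). Part (ii) follows from Proposition
\ref{prop-group} and Theorem \ref{thm-idempotent}.
\end{proof}

\begin{rem}{\rm
Theorems \ref{thm-ideals} and \ref{thm-power} also apply to $\Gamma$. On the other hand, $\Gamma$ does have
completely bounded multipliers outside $B(\Gamma)$, by Bo\.zejko's theorem \cite{Boz85}. By part (ii), each
of them takes infinitely many values.}
\end{rem}

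If $E$ is an infinite Leinert set in a group $G$, then restriction to $E$ is a homomorphism from $A(G)$ onto
$\ell^2(E)$, and $\lambda(s_n)\to0$ weakly for every sequence of distinct points $s_n\in E$. Even the
qualitative forms of these two phenomena are absent from $\Gamma$.

\begin{thm}\label{thm-weak}
$($i$)$ There is no sequence of distinct elements $s_n\in\Gamma$ for which $\lambda(s_n)$ converges weakly
in $C^*_r(\Gamma)$.\\
$($ii$)$ Every weakly compact homomorphism from $A(\Gamma)$ into a Banach algebra has finite rank. In
particular, every reflexive quotient algebra of $A(\Gamma)$ is finite dimensional.
\end{thm}

\begin{proof}
(i) The functions in $A(\Gamma)$ vanish at infinity, so the limit would have to be $0$. By Proposition
\ref{prop-subsets}(i), we may pass to a subsequence lying in a coset of a locally finite subgroup. By Lemma
\ref{lem-amenable}(ii), every convex combination of the $\lambda(s_n)$ then has norm $1$. This contradicts
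Mazur's theorem.

(ii) Let $\Phi$ be a weakly compact homomorphism. Since the finitely supported functions are dense in
$A(\Gamma)$, it is enough to show that $E=\{s:\Phi(\delta_s)\ne0\}$ is finite. Suppose not. By Proposition
\ref{prop-subsets}(i), there are $t\in\Gamma$ and finite subgroups $H_1\subseteq H_2\subseteq\cdots$ such
that $E\cap\bigcup_n tH_n$ is infinite.

The functions $1_{tH_n}$ have norm $1$ in $A(\Gamma)$. So, after passing to a subsequence, the idempotents
$p_n=\Phi(1_{tH_n})$ converge weakly to some $p$. We have $p_kp_n=p_np_k=p_k$ for $k\le n$. It follows that
$p_kp=pp_k=p_k$ for all $k$, and then that $p^2=p$. By Mazur's theorem, there are an $N$ and a convex
combination $q$ of $p_1,\dots,p_N$ with $\norm{p-q}<(1+\norm{\Phi})^{-1}$. For $n\ge N$ we have $qp_n=q$, so
the idempotent
\[p-p_n=(p-q)-(p-q)p_n\]
has norm less than $1$. Hence $p_n=p$ for all $n\ge N$. Now choose $n>N$ and
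$s\in E\cap(tH_n\setminus tH_N)$. Then $\Phi(\delta_s)=\Phi(\delta_s)(p_n-p_N)=0$, which is a
contradiction.
\end{proof}

\subsection{The torsion-free group $\widetilde{\Gamma}$}

We finish this section by showing that torsion is not the reason for these results.

\begin{thm}\label{thm-torsion-free}
There is a finitely generated, torsion-free, non-amenable group $\widetilde{\Gamma}$ which contains no
infinite Leinert set, and for which every integer-valued multiplier of $A(\widetilde{\Gamma})$ has finite
length.
\end{thm}

\begin{proof}
Write $\Gamma=F/N$, where $F$ is a finitely generated free group, and put $\widetilde{\Gamma}=F/[N,N]$. By a
theorem of Higman \cite{Hig}, $F/[N,N]$ is torsion-free for every normal subgroup $N$ of a free group $F$.
The group $\widetilde{\Gamma}$ maps onto $\Gamma$ with abelian kernel. Hence it is not amenable, and it is
asymptotically amenable by Lemma \ref{lem-extension}. Now apply Proposition \ref{prop-leinert} and Theorem
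\ref{thm-idempotent}.
\end{proof}

\section{Open problems and summary}

Our methods leave the following questions unanswered.
\vspace{0.3cm}

Q1. Is there a finitely presented non-amenable group with no infinite Leinert set? Is there a simple one?
\vspace{0.3cm}

An infinite simple group has no proper subgroup of finite index, so it is asymptotically amenable only if
it is amenable. A simple example would therefore need a different idea.
\vspace{0.3cm}

Q2. If $G$ has no infinite Leinert set, must every idempotent of $MA(G)$ belong to $B(G)$?
\vspace{0.3cm}

Q3. The proof of Theorem \ref{thm-idempotent} gives no explicit value for $L(\Gamma,M)$. How fast does the
best value grow with $M$?
\vspace{0.3cm}

Table 1 compares the groups constructed here with the two classical cases. Its first two rows and its
second column record the earlier results discussed in the introduction. The other entries are given by
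Theorems \ref{thm-main} and \ref{thm-torsion-free}.

\begin{table}[ht]
\caption{Comparison with the classical cases}
\begin{tabular}{|p{3.6cm}||p{2.6cm}|p{2.2cm}|p{2.7cm}|}
\hline $G$ & $MA(G)=B(G)$ & $G$ has an infinite Leinert set & all idempotents of $MA(G)$ lie in $B(G)$\\
\hline amenable & yes & no & yes\\
\hline contains $F_2$ & no & yes & no\\
\hline $\Gamma$ ($2$-group with (T)) & no & no & yes\\
\hline $\widetilde{\Gamma}$ (torsion-free) & no & no & yes\\
\hline
\end{tabular}
\end{table}

\end{document}
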